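\documentclass[a4paper,12pt]{amsart}
\usepackage[cm]{fullpage}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\w}{\mathbf w}
\newcommand{\wv}{\check{\mathbf w}}
\newcommand{\kk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
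\newcommand{\cW}{\mathcal W}
\newcommand{\sG}{\mathsf G}
\newcommand{\sK}{\mathsf K}
\newcommand{\msh}{\mu\mathrm{sh}}
\DeclareMathOperator{\mf}{mf}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\ms}{ss}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator*{\colim}{colim}

\title[Milnor fibers with B-fields]{Homological mirror symmetry for Milnor fibers\\ with orbifold groups and B-fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove homological mirror symmetry for the Milnor fiber of any invertible polynomial in at least three variables, divided by any group of diagonal symmetries of determinant one and twisted by any equivariant B-field. The A-model is the microlocal wrapped Fukaya category. The mirror is a noncommutative Landau--Ginzburg model given by a quiver with relations, and each model of this form comes from exactly one B-field. For simple surface singularities, this extends the theorem of Lekili and Ueda to an equivalence over the integral group ring of the root lattice.
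\end{abstract}

\maketitle

\section{Introduction}

An \emph{invertible polynomial} in $N=n+1$ variables and its \emph{transpose} have the form
\begin{align}
\w=\sum_{j=1}^N z_j,\quad z_j=\prod_i x_i^{a_{ji}},\qquad\qquad
\wv=\sum_{i=1}^N u_i,\quad u_i=\prod_j y_j^{a_{ji}}.
\end{align}
We follow the usual convention that $\w$ is a sum of polynomials of Fermat, chain and loop type. That is, the diagonal entries of $A=(a_{ji})$ are at least $2$, and the other entries are $0$ or $1$, with at most one $1$ in each row and column. Every simple singularity is defined by such a polynomial. Let $M=\wv^{-1}(1)$ be the Milnor fiber. Lekili and Ueda \cite{LU1} conjectured a quasi-equivalence
\begin{align}\label{eq:LU}
\cW(M)\simeq\mf(\bA^{n+2},\Gamma_\w,\w+x_0\cdots x_{n+1})
\end{align}
between the wrapped Fukaya category and the category of maximally graded matrix factorizations. The main theorem of \cite{LU2} is \eqref{eq:LU} for simple singularities and $n\ge2$.

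Two families of log general type are treated in \cite{LU1}, and double suspensions of Brieskorn--Pham polynomials in \cite{Li}. Gammage \cite{Ga} obtains a $\bZ/2$-graded version of \eqref{eq:LU}, which is unconditional for Brieskorn--Pham polynomials and depends in general on a conjecture about perverse schobers. For $n=1$, Habermann \cite{Ha} proves \eqref{eq:LU} together with its analog for quotients of $M$ (see also \cite{CCJ}).

The equivalence \eqref{eq:LU} concerns a single member of a family of A-models. Let $G$ be the group of diagonal symmetries of $\wv$. One can divide $M$ by a subgroup $H\subset G\cap\SL_N(\bC)$, and twist by a \emph{B-field}
\begin{align}
b\in H^2_H(M;\kk^\times),
\end{align}
where $\kk$ is the coefficient ring. For $n=2$ and $H=1$, the B-fields form a torus whose dimension is the Milnor number. For $H\ne1$ they include discrete torsion. Twisted categories have been computed for plumbings and for neighborhoods of Kodaira fibers \cite{EL,Le}, where they lead to multiplicative preprojective algebras; see \cite{HLT} for additive deformations.

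In this paper, we find the mirror of every triple $(M,H,b)$. Consider the quiver with vertex set $G/H$ and with arrows $x_1,\dots,x_N$ leaving each vertex. A \emph{skew form} of the mirror consists of the algebra $E$ defined by this quiver and relations
\begin{align}\label{eq:skew}
x_ix_j=q_{ij}\,x_jx_i,\qquad x_1\cdots x_N=0,
\end{align}
together with a central element $\sum_jc_jz_j$. Here the units $q_{ij},c_j\in\kk^\times$ may depend on the vertex. The precise definition, with the $\bZ$-grading, is in Section \ref{sc:skew}. Our main result is the following:

\begin{theorem}\label{th:main}
Let $\w$ be an invertible polynomial with $n\ge2$, let $H\subset G\cap\SL_N(\bC)$, and let $\kk$ be a regular noetherian commutative ring of finite Krull dimension in which the order of $H$ is invertible. There is a bijection $b\mapsto(E_b,\w_b)$ from $H^2_H(M;\kk^\times)$ to the set of skew forms up to rescaling, and for every $b$ there is a $\bZ$-graded quasi-equivalence
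\begin{align}\label{eq:main}
\cW_H(M,b)\simeq\mf(E_b,\w_b).
\end{align}
\end{theorem}

The category $\cW_H(M,b)$ is defined by twisted equivariant microsheaves on an invariant skeleton of $M$, following Nadler and Shende \cite{NS}. For $H=1$ and $b=1$, it is the Floer-theoretic wrapped Fukaya category by \cite[Theorem 1.4]{GPS}. We do not prove a comparison with Floer theory for other $H$ and $b$.

Let $\Gamma_H\subset\Gamma_\w$ be the Berglund--Henningson dual of $H$. The trivial B-field gives a commutative mirror:

\begin{corollary}\label{cr:main}
For $\kk=\bC$, $n\ge2$, and any $\w$ and $H$, one has
\[
\cW_H(M,1)\simeq\mf(\bA^{n+2},\Gamma_H,\w+x_0\cdots x_{n+1}).
\]
\end{corollary}

The case $H=1$ is \eqref{eq:LU}, so Theorem \ref{th:main} contains the main theorem of \cite{LU2}. For $n=2$ and $H=1$, one may also take $\kk=\bZ[H_2(M)]$ and the tautological class $b$, which gives one equivalence over the whole torus of B-fields.

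A B-field on $M$ need not extend to $\bC^N$, so the proof has to be local on $M$. It has four steps. The first is to construct a category $\cG$ and a diagram $\cB$ of categories of ordinary graded matrix factorizations indexed by $\cG$, such that skew forms are classified by $H^2(\cG;\kk^\times)$ and
\begin{align}\label{eq:stepB}
\Fun(\mf(E_b,\w_b),\Mod\kk)\simeq{\lim}^b\,\cB.
\end{align}
Here $\Fun$ denotes exact $\kk$-linear functors and $\lim^b$ is the limit twisted by $b$.

The second step is to compute a skeleton of $M$. It is the image of the skeleton of Fang--Liu--Treumann--Zaslow \cite{FLTZ} under the symplectic cut which produces $\bC^N$ from the cotangent bundle of a torus. This identifies $\cG$ with the homotopy type of $[M/H]$, and writes twisted microsheaves as a limit $\lim^b\cA$.

The third step is to identify each term of $\cB$ with a category of conic microsheaves. The main tool is an explicit functor which folds a matrix factorization into a complex of sheaves on a cube.

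The last step is to assemble these identifications into an equivalence of diagrams
\begin{align}\label{eq:stepAB}
\cB\simeq\cA,
\end{align}
which can then be twisted by any $b$.

Matching an open cover of a skeleton with a closed cover of the mirror is the strategy of \cite{Na,GS}. The idea that filling in the coordinate divisors turns on the potential $\w$ on $\{x_1\cdots x_N=0\}$ is taken from \cite{Ga}. The cut-off in the second step is a variant of tropical localization \cite{Ab,Na,GS,Zh}. In one variable, the third step is a form of the cyclic symmetry of type A quivers \cite{DK}, and the dictionary between graded modules and sheaves that we use is studied in \cite{FLTZ,KZ}.

Sections \ref{sc:skew}, \ref{sc:wrap}, \ref{sc:fold} and \ref{sc:glue} carry out the four steps in this order. Examples are given at the end of Section \ref{sc:glue}.

\section{Skew forms and their matrix factorizations}\label{sc:skew}

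\subsection{Definitions}

We use two systems of coordinates on $\bR^N$, namely $\theta_j$ and $\vartheta_i=\sum_ja_{ji}\theta_j$. Identify $L=\{\vartheta\in\bZ^N\}$ with the lattice of exponents of monomials in $x$. The $j$-th basis vector $e_j$ for the coordinates $\theta$ is then the exponent of $z_j$. The number $|\nu|=\sum_j\theta_j(\nu)$ is the weighted degree of $x^\nu$, and is positive for each variable. For $K\subset\{1,\dots,N\}$, let $\bZ^K$ be the span of the $e_j$ with $j\in K$. For $l\in L$ we write $l_I=(\vartheta_i(l))_{i\in I}$.

The map $\exp(2\pi\sqrt{-1}\,\theta)$ identifies $L/\langle e_1,\dots,e_N\rangle$ with $G$. Let $\Pi\subset L$ be the preimage of $H$, so that $|h|\in\bZ$ for $h\in\Pi$. The group $\Gamma_H$ is the diagonalizable group with character group $L/\{h\in\Pi\mid|h|=0\}$.

Fix a set $R\subset L$ of representatives of $L/\Pi=G/H$. For $\nu\in\bN^N\subset L$, put $I(\nu)=\{i\mid\vartheta_i(\nu)=0\}$. Let $E$ be the free $\kk$-module on symbols $x^\nu1_g$ with $g\in R$ and $I(\nu)\neq\emptyset$. We regard $x^\nu1_g$ as a path from $g$ to the representative $g'$ of $g+\nu$, of degree $2|g+\nu-g'|$.

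\begin{definition}
A \emph{skew form} is an associative $\kk$-algebra structure on $E$ together with a central element $w=\sum_{j,g}c_{j,g}z_j1_g$, where $c_{j,g}\in\kk^\times$. The $1_g$ are required to be the idempotents of the vertices. The product of two composable paths $x^{\nu'}1_{g'}$ and $x^\nu1_g$ is required to be a unit multiple of $x^{\nu+\nu'}1_g$ if $I(\nu+\nu')\neq\emptyset$, and zero otherwise. A \emph{rescaling} multiplies the basis elements by units.
\end{definition}

A \emph{factorization} is a graded module with a linear endomorphism $d$ of degree one such that $d^2=w$. We write $\mf(E,w)$ for the idempotent completion of the dg category of finitely generated right factorizations modulo totalizations of short exact sequences. If all the units are $1$, then these factorizations are the $\Gamma_H$-equivariant coherent factorizations of $\w$ on $\{x_1\cdots x_N=0\}$.

Throughout the paper, $I$ is a non-empty subset of $\{1,\dots,N\}$, and
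\[
K=K(I)=\{j\mid a_{ji}=0\text{ for all }i\in I\},\qquad J=J(I)=\{1,\dots,N\}\setminus K.
\]
Thus $z_j$ survives in $E_I=E/(x_i)_{i\in I}$ exactly when $j\in K$. The algebra $E_I$ is an iterated skew polynomial ring over $\kk^R$, so it is noetherian of finite global dimension. Since $E$ embeds in $\prod_iE_{\{i\}}$, it is noetherian too.

\subsection{Classification}

Let $\cG$ be the category whose objects are pairs $(I,m)$, where $m=(m_i)_{i\in I}$ is a tuple of integers. Morphisms $(I',m')\to(I,m)$ exist only if $I\subset I'$, and are the elements $h\in\Pi/\bZ^{K(I)}$ with $m=m'_I+h_I$. They compose by addition. Let $\cG_I$ be the groupoid of objects with given $I$. The group $H^2(\cG;\kk^\times)$ classifies central extensions $\hat\cG$ of $\cG$ by $\kk^\times$.

\begin{proposition}\label{pr:class}
Skew forms up to rescaling are in bijection with $H^2(\cG;\kk^\times)$.
\end{proposition}

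\begin{proof}
Replace $\cG$ by the equivalent category with objects $(I,g)$, where $g\in R$ and $(I,g)$ stands for $(I,g_I)$. By the substitution $\nu=g'-g-h$, the groupoid $\cG_I$ becomes the action groupoid of $\{\nu\in L\mid\nu_I=0\}/\bZ^K$ on $L/\Pi$. The morphisms $(I',g)\to(I,g)$ with $h=0$ form a disjoint union of posets with initial objects, so every central extension splits over them. After a choice of splitting, a central extension of $\cG$ is the same as a family of central extensions $\hat\cG_I$ with compatible maps $\hat\cG_{I'}\to\hat\cG_I$. Another splitting gives an isomorphic family.

Given such a family, let the line spanned by $x^\nu1_g$ be the one associated with the morphism $\nu\colon g\to g'$ of $\cG_{I(\nu)}$. Define non-zero products by composition in $\hat\cG_{I(\nu+\nu')}$. Since $N\ge3$, the set $I(e_j)$ is non-empty. The morphism $e_j$ is an identity in $\cG_{I(e_j)}$, so the line of $z_j1_g$ has a canonical generator. The sum $w$ of these generators is central.

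Conversely, take a skew form. Each $w_j=\sum_gc_{j,g}z_j1_g$ is central, since the exponents $e_j$ are distinct. Invert the arrows $x_i$ with $i\notin I$ in $E_I$, and set $w_j=1$ for $j\in K$. As the $e_j$ are linearly independent, the result is a twisted groupoid algebra of $\cG_I$, compatibly with inclusions $I\subset I'$. Every non-zero product of paths is non-zero in some $E_I$, so the two constructions are mutually inverse.
\end{proof}

\subsection{Descent}

Let $\cB(I,m)$ be the dg category of factorizations $P$ of $\sum_{j\in K}z_j$ by projective $\kk[x_i]_{i\notin I}$-modules of any rank, graded as
\begin{align}\label{eq:period}
P=(P_l^p)_{l\in L,\ l_I=m,\ p\in\bZ},\qquad P^p_{l+e_j}=P_l^{p+2}\quad(j\in K).
\end{align}
The differential preserves $l$ and raises $p$ by one. A morphism $h\colon(I',m')\to(I,m)$ acts by
\begin{align}
(h^*P)^p_l=(P/x_{I'}P)_{l+h}^{p-2|h|}\qquad(l_{I'}=m'),
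\end{align}
where $x_{I'}P=\sum_{i\in I'}x_iP$. This makes $\cB$ a contravariant diagram on $\cG$.

Let $\hat\cG$ be a central extension with class $b$. The twisted homotopy limit $\lim^b$ of such a diagram is the category of families $(X_a)_{a\in\cG}$ with coherent isomorphisms $X_{a'}\to h^*X_a$, one for each lift $\hat h$ of each morphism $h\colon a'\to a$, depending $\kk^\times$-linearly on $\hat h$.

\begin{proposition}\label{pr:descent}
If $(E_b,\w_b)$ is the skew form associated with $b$, then \eqref{eq:stepB} holds.
\end{proposition}

\begin{proof}
We use the following facts \cite[Sections 3.6, 3.7 and 3.11]{Po}. For a noetherian graded ring $E'$, the ind-completion of $\mf(E',w)$ is the dg category $\Inj(E')$ of factorizations by injective modules. If $E'$ has finite global dimension, one may use projective modules instead, and those of finite rank give compact generators. The right adjoint of restriction of scalars along $E'\to E'/\mathfrak a$ sends $X\in\Inj(E')$ to the submodule killed by $\mathfrak a$.

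Let $\mathfrak a_1,\mathfrak a_2\subset E'$ be graded ideals with $\mathfrak a_1\cap\mathfrak a_2=0$, and put $\mathfrak a_0=\mathfrak a_1+\mathfrak a_2$. We claim that
\begin{align}\label{eq:milnor}
\Inj(E')\simeq\Inj(E'/\mathfrak a_1)\times_{\Inj(E'/\mathfrak a_0)}\Inj(E'/\mathfrak a_2).
\end{align}
This is a version of Milnor patching. If $X$ is injective and $X_r$ is the submodule killed by $\mathfrak a_r$, then $X$ is the push-out of $X_1\leftarrow X_0\to X_2$. Conversely, given such a diagram of injectives with push-out $X$, let $\hat X$ be the injective hull of $X$. For $r=1,2$, the module $\hat X_r$ is an essential extension of the injective $E'/\mathfrak a_r$-module $X_r$. Hence $\hat X_r=X_r$ and $\hat X=X$. This proves \eqref{eq:milnor} for the strict fiber product.

The two functors to $\Inj(E'/\mathfrak a_0)$ are surjective on morphism complexes, so the strict fiber product is a full subcategory of the homotopy fiber product. A homotopy equivalence in $\Inj(E'/\mathfrak a_0)$ is represented by an isomorphism after adding contractible summands. By the Eilenberg swindle, these can be taken of the form $Y\oplus Y[1]$ with differential $(1,w)$ and $Y$ injective. Such summands lift to $E'/\mathfrak a_r$ by taking the injective hull of $Y$. This proves \eqref{eq:milnor}.

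Apply \eqref{eq:milnor} repeatedly to the monomial ideals $(x_1\cdots x_{r-1})$ and $(x_r)$ in quotients of $E$. One obtains $\Inj(E)\simeq\lim_I\Inj(E_I)$, or equivalently $\mf(E,w)\simeq\colim_I\mf(E_I,w)$. Let $\MF(E_I)$ be the category of left factorizations by projective modules. The tensor product identifies $\MF(E_I)$ with $\Fun(\mf(E_I,w),\Mod\kk)$, after multiplying the differential of a right factorization by $(-1)^{\deg}$. Hence
\[
\Fun(\mf(E,w),\Mod\kk)\simeq{\lim}_I\MF(E_I),
\]
with transition functors $P\mapsto P/x_{I'}P$.

It remains to identify $\MF(E_I)$ with $\lim^b(\cB|_{\cG_I})$. By the construction in Proposition \ref{pr:class}, a left factorization over $E_I$ is the same as a strictly twisted-equivariant family $(P^g)_{g\in R}$ of factorizations graded as in \eqref{eq:period}. Its component at $g$ is $P^g_g$, and $x^\nu1_g$ acts by $P^g_g\to P^g_{g+\nu}\cong P^{g'}_{g'}$, with the appropriate shift. This gives functors $\MF(E_I)\to\lim^b(\cB|_{\cG_I})$ compatible in $I$.

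Work on one component of $\cG_I$, with automorphism group $\Delta$. On both sides, the forgetful functor $\operatorname{Res}$ to $\cB(I,m)$ preserves sums and has a left adjoint $\operatorname{Ind}$ with $\operatorname{Res}\operatorname{Ind}=\bigoplus_{h\in\Delta}h^*$. So it suffices to show that induced objects generate $\MF(E_I)$. The group $\Delta\subset\Pi/\bZ^K$ is finitely generated abelian, and its torsion embeds in $H$. Therefore $\kk$ has a finite projective resolution over $\kk[\Delta]$. Tensoring it with $P$ gives a finite resolution of $P$ by summands of induced objects.
\end{proof}

\section{Wrapped Fukaya category of the Milnor fiber}\label{sc:wrap}

\subsection{The skeleton}

Put $\xi_j=\pi|y_j|^2$ and $\theta_j=\arg y_j/2\pi$, and define $t$ by $\xi=At$. The standard Liouville form on $\bC^N$ is
$
\lambda=\sum\xi_jd\theta_j=\sum t_id\vartheta_i.
$
The \emph{cut map} is $\varpi(\theta,\xi)=\sqrt{\xi/\pi}\,e^{2\pi\sqrt{-1}\theta}$, defined for $\xi\geq0$ and applied in each variable. Set
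\begin{align}\label{eq:skeleton}
\Lambda^\circ=\{t\ge0,\text{ and }\vartheta_i\in\bZ\text{ whenever }t_i>0\}\subset T^*\bR^N,\qquad
\Lambda=\varpi(\Lambda^\circ)\setminus\{0\}.
\end{align}
Let $\delta_j\in(0,1/2]$ be the weights of $\wv$. Then $\mu=\sum t_i=\sum\delta_j\xi_j$, and $S=\mu^{-1}(1)$ is an ellipsoid.

\begin{proposition}\label{pr:skeleton}
The Milnor fiber $M$ is $G$-equivariantly Liouville homotopic to the completion of a Liouville hypersurface $F\subset S$ whose skeleton is $\Lambda\cap S$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Consider the K\"ahler potential $\varphi(y)=\min_r(2r+\sum e^{-2\delta_jr}\xi_j)$ of the reduction of $\bC^N$ at $\mu=1$. The minimum is attained at the $r$ for which $(e^{-\delta_jr}y_j)_j\in S$. This rescaling identifies $M$ with the page $\{y\in S\mid\wv(y)>0\}$. It pulls $\lambda$ back to the Liouville form of the exhausting strictly plurisubharmonic function $\varphi|_M$.

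At a critical point of $s\sum\xi_j+(1-s)\varphi$ on $M$, the Lagrange condition and Euler's identity give
\[
\pi\bar y_j\left(s+(1-s)e^{-2\delta_jr}\right)=(s\mu+1-s)\,\partial_j\wv.
\]
So $|d\wv|$ is bounded on these critical points, uniformly in $s\in[0,1]$. Since $|d\wv|$ is proper, they lie in a fixed compact set. Hence $M$ is Liouville homotopic to the page.

\emph{Step 2.} Let $\chi$ be a smooth function with $\chi=0$ on $\bR_{\le0}$ and $\chi'>0$ on $\bR_{>0}$. Put
\[
\chi_s=1-s+s\chi,\qquad f=f_s=\sum_i\chi_s(t_i)u_i,\qquad F_s=\{y\in S\mid f_s(y)\in[\epsilon,\infty)\}.
\]
The Reeb field $\sum\partial_{\vartheta_i}$ rotates $f$, so $F_s$ is transverse to it and is symplectic. On $F_s$, write
\[
v_i=\chi_s(t_i)u_i/f=\alpha_i+\sqrt{-1}\beta_i,\qquad
\sG=\tfrac12A^T\operatorname{diag}(\xi_j^{-1})A+\operatorname{diag}\left(\chi_s'(t_i)/\chi_s(t_i)\right).
\]
Thus $\sum\alpha_i=1$ and $\sum\beta_i=0$, and $\sG_{il}$ is the derivative of $\log|\chi_s(t_i)u_i|$ in $t_l$. (We read $\chi_s'/\chi_s$ as $0$ where $\chi_s=0$.) Solving $\iota_Zd\lambda=\lambda$ on $F_s$ gives the Liouville flow
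\begin{align}\label{eq:flow}
\dot t=t-\alpha,\qquad2\pi\dot\vartheta=\sG\beta-(t^T\sG\beta)\one,\qquad
\dot f/f=\alpha^T\sG(t-\alpha)-\beta^T\sG\beta,
\end{align}
where $\one=(1,\dots,1)$. The functions $\chi_s(t_i)u_i(\sG t)_i$ are bounded, so the last equation gives
\begin{align}\label{eq:convex}
f\dot f\le Cf-\frac1{2\pi}\sum_j\Big|\sum_i\chi_s(t_i)\,\partial_ju_i\Big|^2
\end{align}
with $C$ independent of $s$ and $\epsilon$. By continuity this also holds where some $y_j$ vanishes.

The last term of \eqref{eq:convex} is nowhere zero on $S$. Indeed, the shape of $A$ gives $\sum t_i\xi_i=t^TAt>0$, so some $i$ has $t_i>0$ and $y_i\ne0$. If $u_i\ne0$, then the vector with entries $\sum_l\chi_s(t_l)y_j\partial_ju_l$ is non-zero because $A$ is invertible. Otherwise $u_i=y_i^{a_{ii}}y_l$ with $y_l=0$. The only other monomial involving $y_l$ is divisible by $y_l^2$, so the summand $j=l$ is non-zero.

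It follows that $\dot f<0$ wherever $f$ is small, uniformly in $s$. For small $\epsilon$, the $F_s$ therefore form a $G$-invariant family of Liouville domains. Put $F=F_1$.

\emph{Step 3.} Consider a trajectory which stays in $F$ for all positive time. One has $\dot t_i=t_i$ when $t_i\le0$, and $\dot t_i>0$ when $t_i$ is small and positive, since $\chi(t_i)=o(t_i)$. As $t$ is bounded, there is a set $I$ such that $t_i\equiv0$ for $i\notin I$ and $t_i$ is bounded away from zero for $i\in I$. The equations \eqref{eq:flow} then hold for $(t_I,\vartheta_I)$ with $\sG$ replaced by its $I\times I$ block. This block is bounded and uniformly positive definite.

The form $t^T\sG\,dt=\frac12\sum d\xi_j+\sum_{i\in I} t_i\,d\log\chi(t_i)$ has a primitive $\phi(t)$, which is bounded along the trajectory. By \eqref{eq:flow}, the derivative of $\phi-\log f$ is
\[
(t-\alpha)^T\sG(t-\alpha)+\beta^T\sG\beta.
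\]
This is integrable and uniformly continuous, so $v-t\to0$. Hence $\dot t\to0$, and $\vartheta_I\to0$ for a suitable lift. Moreover $\beta_i=2\pi t_i\vartheta_i+o(|\vartheta_I|)$. Using $\sum\beta_i=0$, we find that $\ell=\sum_{i\in I} t_i\vartheta_i^2$ satisfies
\[
\dot\ell=\beta^T\sG\beta/2\pi^2+o(|\vartheta_I|^2)\ge0
\]
for large time. Since $\ell\to0$, it vanishes eventually. The locus $\vartheta_I=0$ is invariant, so the trajectory lies in $\Lambda$.

Conversely, $f_1$ is positive on the compact set $\Lambda\cap S$, which is thus contained in $F$ for small $\epsilon$. It is invariant by \eqref{eq:flow}.
\end{proof}

\subsection{Twisted microsheaves}

Let $\msh_\Lambda$ be the sheaf of categories of microsheaves of $\kk$-modules on the contactization of $\bC^N=T^*\bR^N$ which are supported on $\Lambda\times\{0\}$. It is the pull-back from $\Lambda\cap S$ of the sheaf which \cite{NS} associates with $F$ and its stable framing induced from $\bC^N$. The action of $H$ lifts to $\msh_\Lambda$, and we use the lift constructed after Lemma \ref{lm:rotation}. A class $b\in H^2_H(M;\kk^\times)=H^2_H(\Lambda;\kk^\times)$ gives an equivariant gerbe, by which we twist $\msh_\Lambda$.

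\begin{definition}
The category $\cW_H(M,b)$ is the opposite of the category of compact objects in the category of $H$-equivariant $b$-twisted global sections of $\msh_\Lambda$.
\end{definition}

For $H=1$, twisting by $b$ is a change of Maslov data in the sense of \cite{NS}. By \cite[Theorem 1.3 and its footnote]{NS}, Liouville homotopic domains with Whitney stratifiable isotropic skeleta have equivalent categories of microsheaves. Since $\Lambda$ is semialgebraic, $\cW_1(M,b)$ is an invariant of $(M,b)$. By \cite[Theorem 1.4]{GPS}, the compact microsheaves on the skeleton of a stably polarized analytic Weinstein manifold with subanalytic skeleton form the opposite of its split-closed wrapped Fukaya category. Every Weinstein manifold can be deformed to such a one, so $\cW_1(M,1)\simeq\cW(M)$.

The open sets $\Lambda_I=\Lambda\cap\{t_I>0\}$ cover $\Lambda$, and $y_j\ne0$ on $\Lambda_I$ for $j\in J$. Let
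\[
\Lambda_{I,m}\subset T^*\bR^J\times\bC^K
\]
be the image of $\Lambda^\circ\cap\{t_I>0,\ \vartheta_I=m\}$ under the cut map in the variables $K$. It is contractible, since shrinking the $t_i$ with $i\notin I$ retracts it onto a convex set. The group $\Pi/\bZ^K$ acts on $\bigsqcup_m\Lambda_{I,m}$ with quotient $[\Lambda_I/H]$. It follows that the nerve of $\cG$ is the homotopy quotient of $M$ by $H$, and
\begin{align}\label{eq:H2}
H^2_H(M;\kk^\times)\cong H^2(\cG;\kk^\times).
\end{align}
Let $\cA(I,m)$ be the category of sections of the pull-back of $\msh_\Lambda$ to $\Lambda_{I,m}$. By descent,
\begin{align}\label{eq:stepA}
\cW_H(M,b)\simeq\left(({\lim}^b\cA)^c\right)^{\mathrm{op}}.
\end{align}

\section{Matrix factorizations and conic sheaves}\label{sc:fold}

\subsection{Microlocal preliminaries}

We write $\Sh(Y)$ for the unbounded derived category of sheaves of $\kk$-modules, and use the results of \cite{KS} in this setting, as in \cite{NS}. All $\Hom$'s are derived. We let $\MS$ be the \emph{antipodal image} of the microsupport of \cite{KS}, so that $\MS(\kk_{(0,\infty)})\subset\{\xi\ge0\}$. For a closed convex cone $\kappa$, an open set $O$ is \emph{$\kappa$-open} if $O+\kappa=O$. In that case the covectors in $\MS(\kk_O)$ lie in the dual cone $\kappa^\vee$.

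\begin{lemma}\label{lm:cutoff}
Let $U$ be open in a vector space, and let $X\in\Sh(U)$.
\begin{enumerate}
\item Let $\Xi$ be a closed convex cone with non-empty interior such that $\MS(X)$ misses $U\times\Int\Xi$. Then $\Hom(X',X)=0$ for every compactly supported $X'$ with $\MS(X')\subset U\times\Xi$.
\item Let $\kappa$ be a proper closed convex cone, and let $D$ be a closed neighborhood of $x\in U$ in the vector space. Suppose that every point near $x$ has a basis of $\kappa$-open neighborhoods $O$ with $O\cap D\Subset U$ and $\Hom(\kk_{O\cap D},X)=0$. Then $\MS(X)$ misses $\{x\}\times\Int\kappa^\vee$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the sheaf $\mathcal Hom(X',X)$ has compact support, and its microsupport misses $U\times\Int\Xi$ by \cite[Corollary 6.4.5]{KS}. The microlocal Morse lemma \cite[Corollary 5.4.19]{KS} for a linear function shows that it has no cohomology. In (2), the direct image of $\Gamma_DX$ to the $\kappa$-topology has zero stalks near $x$. Its pull-back is isomorphic to $\Gamma_DX$ on $\Int\kappa^\vee$ by the cut-off lemma \cite[Proposition 5.2.3]{KS}.
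\end{proof}

The Tamarkin category $\cT(Y)$ is the quotient of $\Sh(Y\times\bR_\tau)$ by the sheaves whose microsupport has non-positive $d\tau$-component \cite{Ta}. Its objects have microsupport in $J^1Y$. One has $\cT(Y)=\Sh(Y)\otimes\cT(\mathrm{pt})$ \cite{KSZ}, and $X\mapsto X\boxtimes\kk_{(-\infty,0]}$ identifies $\Sh(Y)$ with the objects which are conic in $\tau$. Tamarkin's Fourier transform is an autoequivalence of $\cT(Y\times\bR)$ which quantizes the partial Legendre transformation.

Put $\square=(0,1/2)$. Let
\[
\cR\colon\cT(Y\times\square)\xrightarrow{\sim}\cT(Y\times\bR_q)
\]
be the composite of the diffeomorphism $\gamma=-\cot2\pi\theta$, the Fourier transform from $\gamma$ to its dual variable $\sigma$, and the homeomorphism $\sigma=q|q|/2$. Let $p$ be dual to $q$, let $\tau'$ be the Tamarkin variable on the target, and put $y=p+\sqrt{-1}q$ and $\tau=\tau'+pq/2$. Then $d\tau'+p\,dq=d\tau+\lambda$. The homeomorphism is smooth for $q\ne0$, where $p=-\gamma|q|$ and $\xi\,d\theta=\sigma\,d\gamma$. Hence on $\{\xi\ne0\}$ the functor $\cR$ quantizes the contact transformation
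\begin{align}\label{eq:chart}
(\theta,\xi,\tau)\mapsto(\varpi(\pm\theta,\pm\xi),\tau),\qquad\pm=\operatorname{sign}\xi,
\end{align}
whose image is $\{y\notin\bR\}$.

Applying $\cR$ in several variables, we get a fully faithful functor
\[
\cR\colon\Sh(Y\times\square^K)\to\cT(Y\times\bR^K).
\]
It intertwines the scaling of $\tau$ with the scaling $(q,\tau')\mapsto(rq,r^2\tau')$. So its image consists of the objects which are conic for the latter action. Their microsupports lie in the zero set $\{\tau=0\}$ of the moment map. We write $\ms(X)\subset T^*Y\times\bC^K$ for the microsupport of $\cR X$.

\begin{lemma}\label{lm:conic}
For a closed conic subset $Z\subset T^*Y\times\bC^K$, microlocalization gives an equivalence from $\{X\in\Sh(Y\times\square^K)\mid\ms(X)\subset Z\}$ to $\msh_Z(Z)$.
\end{lemma}

\begin{proof}
We may take $Z=\{\tau=0\}$. Both sides are sheaves on $Y$. The orbits of the scaling are the characteristic leaves of $Z$, so $\msh_Z$ is constant along them \cite[Proposition 6.6.2]{KS}. Its direct image to $Y$ is therefore its restriction to the zero section $Y\times\{0\}$. We construct an inverse on stalks.

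Let $X'$ be a sheaf whose microsupport lies in $Z$ on a neighborhood $\Omega$ of $U\times\{0\}$, where $U\subset Y$ is open. Let $a$ be the action map of $\bR_{>0}$. For an open interval $T\subset\bR_{>0}$, put $X'_T=\pr_*\Gamma_Ta^*X'$. The specialization $\psi X'=\colim_{\rho\to0}X'_{(0,\rho)}$ is conic, and equals $X'$ if $X'$ is conic.

Let $\Omega'$ be open with $r\Omega'\subset\Omega$ for all $r<\rho$. Over $\Omega'\times(0,\rho)$, the $dr$-component of $\MS(a^*X')$ vanishes, being a multiple of $\tau$. Apply Lemma \ref{lm:cutoff}(1) to the external product of a sheaf $\kk_{O\cap D}$, with $D$ a half-space, and the constant sheaf on a half-open interval. Lemma \ref{lm:cutoff}(2) then shows that all restrictions $X'_T\to X'_{T'}$ with $T'\subset T\subset(0,\rho)$ are isomorphisms on $\Omega'$. Hence $\psi X'\cong r^*X'$ on $\Omega'$ for $r<\rho$, naturally in $X'$.

Taking $r=1$ shows that $\psi X'\cong X'$ near $U\times\{0\}$. Letting $\rho\to0$ shows that $\psi X'$ vanishes in $\cT(U\times\bR^K)$ if $X'$ vanishes on $\Omega$. Thus $\psi$ is the required inverse.
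\end{proof}

\subsection{Folding}

Consider factorizations of $z$ over $\kk[z^{\bQ_{\ge0}}]$, graded by $(a,p)\in\bQ\times\bZ$ with $P^p_{a+1}=P^{p+2}_a$. For rational $u<v<u+1$, let $\sK_{u,v}$ be the free factorization with generators $\mathsf a$ and $\mathsf b$ of degrees $(u,0)$ and $(v,-1)$, and
\[
d\mathsf b=z^{v-u}\mathsf a,\qquad d\mathsf a=z^{1+u-v}\mathsf b.
\]
The complex $\hom(\sK_{u,v},P)$ has underlying graded module $P_u\oplus P_v[-1]$, and is functorial for increasing $u$ and $v$. Let $\cC$ be the derived category of modules over the dg category formed by the $\sK_{u,v}$. Define
\begin{align}\label{eq:fold}
\Phi\colon\cC\to\Sh(\square),\qquad\Phi P=\text{the sheafification of }(a,c)\mapsto\hom(\sK_{-c,a},P).
\end{align}

\begin{lemma}\label{lm:rotation}
The functor $\Phi$ has a fully faithful right adjoint. For $s\in\bQ$, the functor $\cR\Phi$ intertwines the translation $\sK_{u,v}\mapsto\sK_{u+s,v+s}$ with a quantization $R_s$ of the rotation of $\bC$ by $2\pi s$.
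\end{lemma}

\begin{proof}
By base change we may take $\kk=\bZ$. The complex $\hom(\sK_{u,v},\sK_{u',v'})$ is a shift of $\bZ$ if exactly one of $u,v$ lies in the arc $[u',v')$ of $\bR/\bZ$, and is acyclic otherwise. It follows that $\Phi\sK_{-c,a}=\bZ_{(a,c)}$, and that $\Phi$ is fully faithful on these objects. They generate $\cC$, by the triangles $\sK_{v,v'}\to\sK_{u,v'}\to\sK_{u,v}$. So the right adjoint sends a sheaf to its presheaf of sections on intervals, and the counit is an isomorphism.

A rotation is a product of shears $p\mapsto p+cq$ and Legendre transformations. It is therefore quantized by a $\cT(\mathrm{pt})$-linear autoequivalence $R_s$ which preserves conic objects.

Extend $X\in\Sh(\square)$ by zero to $\bR$, and suppose that it has finitely many non-zero codirections in its microsupport. These correspond to the rays of $\ms(X)$ by \eqref{eq:chart}. This includes the end points, because the half-lines $\gamma\to\mp\infty$ of the zero section go to the rays $\pm p\geq0$. A compactly supported sheaf with two such codirections is constant on an interval or a point. Thus the sheaves with $\ms$ in the two rays of angles $2\pi u$ and $2\pi v$ form a copy of $\Mod\bZ$, and by \eqref{eq:fold} the object $\Phi\sK_{u,v}$ corresponds to a shift of $\bZ$. Hence $R_s\cR\Phi\sK_{u,v}$ is a shift of $\cR\Phi\sK_{u+s,v+s}$.

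The objects $\sK_{0,v}$ with $0<v<1$ generate $\cC$, and $\hom(\sK_{0,v},\sK_{0,v'})$ is $\bZ$ in degree zero for $v\ge v'$ and is acyclic otherwise. So all these shifts agree, and we absorb them into $R_s$. The two functors now differ by a $1$-cocycle with values in $\{\pm1\}$ on a totally ordered set, which is a coboundary.
\end{proof}

Consequently the tensor power $\Phi\colon\Sh(Y)\otimes\cC^{\otimes K}\to\Sh(Y\times\square^K)$ is a localization whose kernel is invariant under translations. The group $H$ acts on $\cC^{\otimes N}$ by $(h^*P)_a^p=P^{p-2|h|}_{a+h}$. This action descends to $\Sh(\square^N)$, and so to $\cT(\bR^N)\simeq\Sh(\square^N)\otimes\cT(\mathrm{pt})$. There each element acts by a quantization of the corresponding rotation. This is the action on $\msh_\Lambda$ used in Section \ref{sc:wrap}.

For $X\in\Sh(Y\times\square^K)$ and $s\in\bQ^K$, we write $X^s$ for $\cR^{-1}R_{-s}\cR X$, translated to $Y\times(s+\square^K)$. Then $\MS(X^s)$ is the preimage of $\ms(X)$ under $\varpi$ on $\{\xi_K>0\}$. Moreover $(\Phi P)^s$ is given by \eqref{eq:fold} with $\sK_{2s-c,a}$ in place of $\sK_{-c,a}$.

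Call a sheaf of $\kk$-modules on $Y\times\bR^K$ \emph{monotone} if it is pulled back from the topology of open sets stable under $\bR^K_{\ge0}$. Its sections over the sets $\{\theta>a\}$ form a sheaf of $\bQ^K$-graded modules on $Y$. A \emph{monotone factorization} is a graded monotone sheaf $P$ with the periodicity \eqref{eq:period} and a differential with $d^2=\sum_{j\in K}z_j$. It defines an object of $\Sh(Y)\otimes\cC^{\otimes K}$. By \eqref{eq:fold}, $\Phi P$ is a complex of sheaves whose underlying graded sheaf is
\begin{align}\label{eq:sheets}
\bigoplus_{\varepsilon\in\{\pm\}^K}\varepsilon^*P\,[-\#\{j\mid\varepsilon_j=+\}],
\end{align}
where $\varepsilon\colon\square^K\to\bR^K$ is $\theta\mapsto(\varepsilon_j\theta_j)_j$. In particular, $\Phi$ is exact and preserves filtered colimits of monotone factorizations. Let $\MS(P)$ be the microsupport of the underlying graded sheaf of $P$.

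\begin{lemma}\label{lm:estimate}
Let $P$ be a monotone factorization.
\begin{enumerate}
\item One has $\ms(\Phi P)\subset\varpi(\MS(P))$.
\item Suppose that $z_j^{1/2}$ kills $P$ for all $j$ in a subset $K'\subset K$. Over $\{s_j<\theta_j<s_j+1/4\text{ for }j\in K'\}$, the terms of $(\Phi P)^s$ with $\varepsilon_j=+$ for all $j\in K'$ form a subcomplex, whose inclusion is an isomorphism on $\{\xi_{K'}>0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The microsupport of a complex lies in the closure of the union of those of its terms. The term $\varepsilon^*P$ has microsupport in $\{\varepsilon_j\xi_j\ge0\}$. By \eqref{eq:chart}, this proves (1) where no $y_j$ is real. By Lemma \ref{lm:rotation}, it holds where no $y_j$ is zero.

The latter locus is dense in $\ms(X)$ for any $X$. Otherwise, take a point outside its closure with the fewest vanishing coordinates. Near this point $\ms(X)$ lies in a symplectic submanifold $\{y_j=0\}$, which contradicts involutivity \cite[Theorem 6.5.4]{KS}. Since $\varpi(\MS(P))$ is closed, (1) follows.

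In (2), the differential leaves a term with $\varepsilon_j=+$ through $z_j^{1+u-v}$, where $v-u<1/2$, and this is zero. Each term of the quotient has $\xi_j\le0$ for some $j\in K'$.
\end{proof}

\subsection{The local equivalence}

Fix $(I,m)$. The affine space $V=\{\vartheta_I=m\}\subset\bR^N$ is a product $B\times\bR^K$ with $B\subset\bR^J$. It has coordinates $\vartheta_i$ for $i\notin I$, with dual coordinates $t_i$. Define $\Lambda_V^\circ\subset T^*V$ by the conditions in \eqref{eq:skeleton}. For open $U\subset B$, put
\[
\cS(U)=\{X\in\Sh(U\times\square^K)\mid\ms(X)\subset\varpi(\Lambda_V^\circ)\}.
\]
A graded module $P$ defines a sheaf on $V$ whose stalk at $\vartheta$ is $P_{\lceil\vartheta\rceil-\one}$. The free module generated in degree $l$ gives the constant sheaf on $\{\vartheta>l\}$. In this way the objects of $\cB(I,m)$ become monotone factorizations with $\MS\subset\Lambda^\circ_V$.

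We will use the following observation, which is immediate for free modules:
\begin{itemize}
\item[$(*)$] If $P$ is projective, then the kernel of the map from $P$ to the part of $P/x_{I'}P$ of degrees $l_{I'}=m'$ has microsupport disjoint from $\{t_{I'}>0\}$ over $\{\max_{i\in I'}|\vartheta_i-m'_i|<1\}$.
\end{itemize}

\begin{proposition}\label{pr:local}
The functor $\Phi\colon\cB(I,m)\to\cS(B)$ is an equivalence.
\end{proposition}

\begin{proof}
It lands in $\cS(B)$ by Lemma \ref{lm:estimate}. If $K=\emptyset$, the statement is the usual description of sheaves with microsupport in $\Lambda_V^\circ$ as representations of the poset $\bZ^{\dim V}$ (cf.~\cite{FLTZ}). So let $K\ne\emptyset$.

\emph{Step 1: generators.} Call a decomposition $I'\sqcup I''$ of the complement of $I$ \emph{admissible} if each $z_j$ with $j\in K$ involves a variable from $I'$. We write $\vartheta=(\vartheta',\vartheta'')$ and $t=(t',t'')$ accordingly. The module $\kk[x_i]_{i\in I''}$, generated in degree $l$, is then a factorization with $d=0$. Its Koszul stabilization $C=C(I',l)$ is a compact object of $\cB(I,m)$, and
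\begin{align}\label{eq:koszul}
\Hom(C,P)\cong(P/x_{I'}P)_{l+(\one,0)}[-\#I'].
\end{align}

These objects generate. Indeed, suppose that all the complexes \eqref{eq:koszul} are acyclic, and restrict $P$ to a torus orbit of the affine space. If the potential vanishes there, we get an acyclic complex of projectives over a ring of finite global dimension, which is contractible. Otherwise some $z_j$ with $j\in K$ is invertible on the orbit. Graded modules on the orbit are induced from graded modules over the subring spanned by the monomials with exponent in $\bZ^K$. The derivation $\partial/\partial z_j$ preserves this subring and sends the potential to $1$, so differentiating $d$ gives a contraction. Thus $P$ is contractible on every orbit. For $P'$ of finite rank, the complex of projective modules $P'^\vee\otimes P$ is then acyclic on every orbit, hence acyclic. So $P\simeq0$.

\emph{Step 2: morphisms from $\Phi C$.} Take $l=0$ to simplify notation, and let $X\in\cS(B)$. Choose $\rho$ so large that
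\[
\kappa=\Big\{\vartheta\ge0\ \Big|\ \vartheta_i\le\rho\sum_{i'\in I'}\vartheta_{i'}\text{ for }i\in I''\Big\}
\]
contains $e_j$ for all $j\in K$. Then
\[
\{t'>0,\ t''=0\}\subset\Int\kappa^\vee\subset\{\xi_K>0,\ t'>0\}.
\]
For a box $Q=\prod_{i\in I'}(a_i,c_i]$ with sides at most $1$ and an open box $W\subset\bR^{I''}$, put
\[
Z(Q,W)=\big((\{a\}\times W)+\Int\kappa\big)\cap\{\vartheta'\le c\}.
\]
Let $Z$ be a set of this form, or a part of one which is locally closed in the $\kappa$-topology. The sheaf $\kk_Z$ is monotone and is killed by every $z_j$. So the sum of its shifted $\bZ^K$-translates is a monotone factorization $\kk_Z^{\mathrm{per}}$ with $d=0$. Put $h(Z)=\Hom(\Phi\kk_Z^{\mathrm{per}},X)$. In particular,
\[
\Hom(\Phi C,X)=h\big((0,1]^{I'}\times\bR_{>0}^{I''}\big).
\]

If $Z$ is small, then it is relatively compact in some $B\times(s+\square^K)$, and $h(Z)=\Hom(\kk_Z[-\#K],X^s)$. Since $\MS(X^s)\cap\{\xi_K>0\}\subset\Lambda_V^\circ$, Lemma \ref{lm:cutoff}(1) with $\Xi=\kappa^\vee\cap\{\pm t_i\ge0\}$ shows that $h(Z)=0$ for small $Z$ in each of the following cases:
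\begin{itemize}
\item[(a)] $\MS(\kk_Z)\subset\{t_i\le0\}$ for some $i\in I''$;
\item[(b)] for some $i$, one has $\MS(\kk_Z)\subset\{t_i\ge0\}$ and $Z\subset\{k<\vartheta_i\le c\}$ with $k\in\bZ$ and $c<k+1$.
\end{itemize}
In case (b), one first writes $\kk_Z$ as the colimit of its subsheaves on $\{\vartheta_i>k+\epsilon\}$.

Fix a small $Q$. The presheaf $W\mapsto h(Z(Q,W))$ turns increasing unions into limits. It also satisfies Mayer--Vietoris for two overlapping boxes which differ in one factor. For small $W$, it does not change when an upper end point of $W$ moves, by (a). The two properties extend this to all $W$, including unbounded ones. By (b), the lower end points of a small $W$ can be moved near $0$ as well. So for small $\eta$ and $W\subset(0,\eta)^{I''}$,
\[
h(Z(Q,W))\cong h(Q\times\bR^{I''}_{>0}).
\]
If some factor of $Q$ contains no integer, then the left side vanishes by (b). Subdividing $(0,1]^{I'}$ and $Q$ into smaller boxes, we conclude that for small $Q\subset(0,2)^{I'}$ and $W\subset(0,\eta)^{I''}$,
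\begin{align}\label{eq:microstalk}
h(Z(Q,W))\cong\begin{cases}\Hom(\Phi C,X)&\one\in Q,\\0&\one\notin Q,\end{cases}
\end{align}
naturally in $X$.

\emph{Step 3: the objects $\Phi C$ generate $\cS(B)$.} Suppose that $\Hom(\Phi C,X)=0$. Apply \eqref{eq:microstalk} and Lemma \ref{lm:cutoff}(2) with $x=(\one,\frac\eta2\one)$ and $D=\{\vartheta'\le(1+\eta)\one\}$. It follows that $\ms(X)$ misses a point in the image of the cell
\[
\{\vartheta'=\one,\ \vartheta''\in(0,1)^{I''},\ t'>0,\ t''=0\}.
\]
This cell is a connected smooth open subset of $\Lambda_V^\circ$, so $\ms(X)$ misses all of it by involutivity. As $C$ varies, these cells cover $\Lambda_V^\circ\cap\{\xi_K>0\}$ up to strata of smaller dimension. Involutivity and the density statement in the proof of Lemma \ref{lm:estimate} show that an object orthogonal to all $\Phi C$ is zero.

\emph{Step 4: full faithfulness.} Let $X=\Phi P$, and let $Z=Z(Q,W)$ be small with $Q=(1-\eta,1]^{I'}$ and $W=(0,\eta)^{I''}$. Let $P'$ be the quotient of the sheaf $P/x_{I'}P$ obtained by restricting to $\{\vartheta_i\in\bZ+(0,1/4]\text{ for }i\in I'\}$. It is killed by every $z_j^{1/2}$. By $(*)$ and Lemma \ref{lm:estimate}, for a suitable $s$ the maps
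\[
(\Phi P)^s\to(\Phi P')^s\leftarrow P'[-\#K]
\]
are isomorphisms on $\Int\kappa^\vee$ near the closure of $Z$. Lemma \ref{lm:cutoff}(1) now gives
\[
h(Z)\cong\Hom(\kk_Z,P')\cong(P/x_{I'}P)_{(\one,0)}[-\#I'],
\]
where the last step uses $\Gamma_{(-\infty,1]}\kk_{(1,\infty)}=\kk_{\{1\}}[-1]$. With \eqref{eq:koszul} and \eqref{eq:microstalk}, we obtain an isomorphism $\Hom(C,P)\cong\Hom(\Phi C,\Phi P)$ natural in $P$.

By Yoneda's lemma, this isomorphism has the form $g\mapsto\Phi(g)\circ v$ for an endomorphism $v$ of $\Phi C$. Choose an endomorphism $u$ of $C$ with $\Phi(u)v=\mathrm{id}$. Then $u$ acts surjectively on each $\Hom^p(C',C)\cong\Hom^p(\Phi C',\Phi C)$, for every generator $C'$. These $\kk$-modules are finitely generated, because the weights of $\w$ are positive. So $u$ acts bijectively, and $u$ and $v$ are isomorphisms. Hence $\Phi$ itself is bijective on $\Hom(C,P)$.

Since $\Phi$ preserves colimits, it is fully faithful by Step 1, and essentially surjective by Step 3.
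\end{proof}

\section{Homological mirror symmetry with B-fields}\label{sc:glue}

\subsection{The equivalence of diagrams}

\begin{theorem}\label{th:diagram}
The $\cG$-diagrams of $\kk$-linear categories $\cB$ and $\cA$ are equivalent.
\end{theorem}

\begin{proof}
\emph{Step 1: a morphism of diagrams.} Let $\cU$ be the category of triples $u=(I,m,U)$, where $U\subset\bR^{J}$ is an open box with rational corners and sides at most $1/4$. A morphism $u'\to u$ is a morphism $h$ in $\cG$ which carries the projection of $U'$ into $U$. Put $\Lambda_u=\Lambda_{I,m}\cap\{\theta_J\in U\}$. This embeds in $\Lambda$ as an open set.

View $P\in\cB(I,m)$ as an $L$-graded $\kk[x_1,\dots,x_N]$-module killed by $x_I$. It defines a monotone sheaf on $\bR^N$, supported on the slab $\{\vartheta_I\in m+(0,1]^I\}$. Let $P_u$ be its restriction to the closed set
\[
\{\theta_J\in\overline U,\ \vartheta_I\in m+[0,1/4]^I\}-\{\theta\ge0\}\qquad\text{(Minkowski difference)}.
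\]
This is a monotone quotient of $P$. It is killed by $z_j^{1/2}$ for $j\in J$, and is supported over $\overline U-[0,1/4]^J$. The shifted $\bZ^J$-translates of $P_u$ thus have disjoint supports, and their sum $T_uP$ is a monotone factorization in all $N$ variables. On the open set
\[
O_u=\{\theta_J\in U,\ |\vartheta_i-m_i|<1/4\text{ for }i\in I\}
\]
it agrees with $P$. By Lemma \ref{lm:estimate}(1), $\cR\Phi T_uP$ therefore defines an object of $\msh_\Lambda(\Lambda_u)$.

For $h\colon u'\to u$, the sheaf $T_{u'}h^*P$ is a quotient of $h^*T_uP$. These quotient maps are natural in $P$ and strictly compatible with composition, since all the sheaves are quotients of the sum of the translates of $P$. By $(*)$ on $O_{u'}$ and Lemma \ref{lm:estimate}(1), they become isomorphisms on $\Lambda_{u'}$. The functor $\cR\Phi$ is $H$-equivariant by the definition of the action. So we have a morphism of $\cU$-diagrams $\cB(I,m)\to\msh_\Lambda(\Lambda_u)$.

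The sets $\Lambda_{u'}$, indexed by the $u'$ equipped with a morphism to $(I,m)$ in $\cG$, are open subsets of $\Lambda_{I,m}$. Those which contain a given point form a cofiltered family. Hence $\cA$ is the right Kan extension of $u\mapsto\msh_\Lambda(\Lambda_u)$, and we obtain a morphism $\Psi\colon\cB\to\cA$.

\emph{Step 2: charts.} Fix $(I,m)$. For a box $U$ as above, let $\cQ(U)$ be the quotient of $\Sh(U\times\square^K)$ by the objects whose $\ms$ misses $\{\xi_J>0\}$. Let $s$ be the lower corner of $U$, extended by $s_K=0$. The functor
\[
\rho_U\colon\cC^{\otimes N}\to\cQ(U),\qquad P\mapsto(\Phi P)^s|_{U\times\square^K}
\]
is a localization by Lemma \ref{lm:rotation}.

If $U'\subset U$, then $s\le s'$, and the functoriality of $\sK_{2s-c,a}$ gives a map $\rho_U|_{U'}\to\rho_{U'}$, compatible with composition. When only $s_j$ changes, the sections of its cone do not depend on the lower end point $a_j$. So the cone has $\xi_j\le0$ and vanishes in $\cQ(U')$. Thus the $\rho_U$ are compatible with restriction.

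Let $\Omega_U\subset\bC^N$ be the open set where $y_j\neq0$ for $j\in J$ and $\theta_J\in U$. The functor $\cR\Phi\colon\cC^{\otimes N}\to\msh(\Omega_U)$ kills the kernel of $\rho_U$. By the universal property of localization, it factors through functors
\[
\iota_U\colon\cQ(U)\to\msh(\Omega_U),
\]
coherently in $U$. By \eqref{eq:chart} and Lemma \ref{lm:rotation}, each $\iota_U$ is microlocalization on $T^*U\times\bC^K$ followed by a quantized contact transformation.

\emph{Step 3: identification of $\Psi$.} Let $i\colon B\times\square^K\to\bR^J\times\square^K$ be the inclusion. By \cite[Proposition 6.6.1]{KS}, $i_*$ identifies microsheaves on the preimage of $\varpi(\Lambda_V^\circ)$ in $T^*\bR^J|_B\times\bC^K$ with the pull-back of microsheaves on $\varpi(\Lambda_V^\circ)$. The set $\Lambda_{I,m}$ is the open part $\{t_I>0\}$ of this preimage, and its fibers over $\varpi(\Lambda_V^\circ)$ are open orthants. By Lemma \ref{lm:conic}, each
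\[
\iota_U\,i_*\colon\cS(U\cap B)\to\msh_\Lambda(\Lambda_u)
\]
is therefore an equivalence. These glue to an equivalence $\iota\colon\cS(B)\to\cA(I,m)$.

For $P\in\cB(I,m)$, consider the sheaf $P^\flat=\kk_{m+(0,1/4]^I}\boxtimes P$, where the product is taken in the coordinates $\vartheta$. It agrees with $T_uP$ over $U$. Regard it as a monotone factorization in the variables $K$ with parameter space $\bR^J$. By Lemma \ref{lm:estimate}(2), the natural map $\Phi P^\flat[-\#J]\to\rho_UT_uP$ is an isomorphism in $\cQ(U)$, compatibly in $U$.

Now resolve each factor $\kk_{(0,1/4]}$ by $\kk_{[0,1/4]}\to\kk_{\{0\}}$. This gives a natural map $i_*\Phi P[-\#I]\to\Phi P^\flat$. Every other term of the resolution has some $t_i\le0$ with $i\in I$ near $\vartheta_I=m$. By Lemma \ref{lm:estimate}(1), the map is an isomorphism on $\Lambda_{I,m}$. We conclude that
\[
\Psi_{I,m}\cong\iota\circ\Phi\,[-\#I-\#J],
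\]
which is an equivalence by Proposition \ref{pr:local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The bijection is Proposition \ref{pr:class} combined with \eqref{eq:H2}. Proposition \ref{pr:descent} and Theorem \ref{th:diagram} give
\[
{\lim}^b\cA\simeq{\lim}^b\cB\simeq\Fun(\mf(E_b,\w_b),\Mod\kk).
\]
The compact objects on the right form the opposite of $\mf(E_b,\w_b)$, so \eqref{eq:main} follows from \eqref{eq:stepA}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cr:main}]
We use derived Kn\"orrer periodicity \cite[Theorem 1.2]{Hi}. Let a reductive group act on a smooth quasi-projective complex variety $Y$, and let $f\neq0$ and $w$ be semi-invariant functions such that $w$ is flat on $\{f=0\}$. Then the equivariant coherent factorizations of $w$ on $\{f=0\}$ are derived equivalent to those of $w+x_0f$ on $\bA^1\times Y$. Take $Y=\bA^N$, $f=x_1\cdots x_N$, and the group $\Gamma_H$. Each variable occurs in at most two of the $N\geq3$ monomials of $\w$, so $\w$ is non-constant on every component of $\{f=0\}$, and is flat there.
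\end{proof}

\subsection{Simple surface singularities}

Let $n=2$ and $H=1$, and let $\wv$ define a simple singularity. Then $H_2(M)$ is the root lattice, so the skew forms are parametrized by the maximal torus of the adjoint group of the same type. The equivalence of \cite{LU2} concerns the identity of this torus over $\bC$.

In types $A_\ell$, $E_6$ and $E_8$, and more generally for $\wv=y_1^{p_1}+y_2^{p_2}+y_3^{p_3}$, the parametrization is explicit. The skeleton is the join of the three sets $\bZ/p_j$, and the quiver is the cubical grid on their product. The join of three pairs of consecutive elements is an octahedral sphere, and these spheres span $H_2(M)$. Each of them corresponds to a unit cube of the grid. By the construction in Proposition \ref{pr:class}, the value of $b$ on the sphere is the product of the six constants $q_{ij}^{\pm1}$ of \eqref{eq:skew} on the oriented faces of the cube.

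If $\kk$ is a field and this product differs from $1$, then the commutation relations alone force the diagonal $x_1x_2x_3$ of the cube to vanish. This is why the mirror of a B-field is a deformation of $\{x_1x_2x_3=0\}$ rather than of the ambient space.

\subsection{Fermat polynomials}

Let $\wv=y_1^d+\dots+y_N^d$ and $H=G\cap\SL_N(\bC)$, so that $\Gamma_H=\mathbb G_m$. Choose $q_{ij}=q_{ji}^{-1}\in\bC^\times$ with $q_{ij}^d=1$. The element $\sum x_i^d$ is central in
\[
\bC\langle x_1,\dots,x_N\rangle/(x_ix_j-q_{ij}x_jx_i\ (i\ne j),\ x_1\cdots x_N),
\]
and the covering of this algebra defined by its $\bZ/d$-grading is a skew form. By Theorem \ref{th:main}, in every dimension $n\ge2$ the graded factorizations of this quantum Fermat polynomial are mirror to $[M/H]$ with the B-field determined by the $q_{ij}$.

\end{document}
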